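\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\del}{\partial}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{Id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[$l^{p}$-Cohomology of Amenable Linear Groups]{Vanishing of Reduced $l^{p}$-Cohomology for Amenable Linear Groups in Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
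\maketitle
\tableofcontents

\section{Introduction}

In \cite{H1,H2} Hayes constructed an $l^{p}$-dimension for representations of sofic groups, used it to define $l^{p}$-Betti numbers, and computed these for free groups when $p\leq 2$. One reason for wanting such a dimension is Gromov's conjecture that the reduced $l^{p}$-cohomology of an infinite amenable group vanishes. Here we prove this conjecture, in every degree and for every $1<p<\infty$, for linear groups in characteristic zero. We begin with the definitions. All groups called $\Gamma$ are countable and discrete, and $p,q\in(1,\infty)$ satisfy $\frac1p+\frac1q=1$.

\begin{definition}
A \emph{scale} in $\Gamma$ is a finite symmetric subset $F$ containing $e$. A tuple $(g_{0},\dots,g_{k})\in\Gamma^{k+1}$ is \emph{$F$-small} if $g_{i}^{-1}g_{j}\in F$ for all $i,j$.
\end{definition}

\begin{definition}
Let $C^{k}_{p}(\Gamma)$ be the space of functions $\omega\colon\Gamma^{k+1}\to\CC$ whose restriction to the $F$-small tuples is $p$-summable for every scale $F$. The $l^{p}$-norms of these restrictions make it a Fr\'echet space. Set
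\[(\delta\omega)(g_{0},\dots,g_{k+1})=\sum_{i=0}^{k+1}(-1)^{i}\omega(g_{0},\dots,\widehat{g_{i}},\dots,g_{k+1}).\]
The \emph{reduced $l^{p}$-cohomology} of $\Gamma$ is
\[H^{k}_{l^{p}}(\Gamma)=\frac{\ker(\delta)\cap C^{k}_{p}(\Gamma)}{\overline{\delta(C^{k-1}_{p}(\Gamma))}}.\]
\end{definition}

This is the reduced cohomology of $\Gamma$ with coefficients in $l^{p}(\Gamma)$, and it requires no finiteness assumption. If $\Gamma$ acts properly and cocompactly on a contractible simplicial complex $X$, then the chains of $X$ form a finitely generated projective resolution of $\CC$ over $\CC[\Gamma]$. Comparing resolutions identifies $H^{k}_{l^{p}}(\Gamma)$ with the space $H^{k}_{l^{p}}(X)$ of \cite{Gro,H2}. Hayes' Betti number $\beta^{(p)}_{\Sigma,k}(X,\Gamma)$ is the $l^{p}$-dimension of this space with respect to a sofic approximation $\Sigma$.

Cheeger and Gromov \cite{CG} proved that $H^{k}_{l^{2}}(\Gamma)=0$ for all $k$ when $\Gamma$ is infinite and amenable. The conjecture that $2$ can be replaced by $p$ goes back to \cite[Section 8]{Gro}; see also the introductions of \cite{Tes,MP}. The proof for $p=2$ uses continuity properties of von Neumann dimension, and Monod and Petersen \cite{MP} showed that no dimension can have these properties when $p>2$, even for $\Gamma=\ZZ$.

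Most of the literature on the conjecture concerns degree one. Tessera \cite{Tes} proved $H^{1}_{l^{p}}(\Gamma)=0$ for groups with controlled F\o lner sets, among them the polycyclic groups, and Thom \cite{Tho} has extended this to more general coefficients. Gournay \cite{Gou} proved it for finitely generated amenable groups when $p\leq 2$, and for Liouville groups for all $p$. Vanishing in all degrees is known for groups with infinite center \cite{Gro,Kap}, and hence for virtually nilpotent groups. We know of no earlier proof in all degrees even for polycyclic groups. Our main result is the following.

\begin{theorem}\label{T:main}
Let $\Gamma$ be a countably infinite amenable subgroup of $GL_{n}(K)$, where $K$ is a field of characteristic zero. Then
\[H^{k}_{l^{p}}(\Gamma)=0\quad\text{for all $k\geq 0$ and all $1<p<\infty$.}\]
\end{theorem}

The proof applies to several other classes of groups, not all of them linear or amenable.

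\begin{theorem}\label{T:more}
The conclusion of Theorem \ref{T:main} holds for a countably infinite group $\Gamma$ in each of the following cases.
\begin{enumerate}
\item[(a)] Some finite index subgroup of $\Gamma$ has a torsion-free nilpotent commutator subgroup.
\item[(b)] $\Gamma$ is amenable and is linear over a global field of any characteristic.
\item[(c)] $\Gamma=A\wr Q$, where $A\neq\{e\}$ is finitely generated, torsion-free and nilpotent, and $Q$ is any infinite finitely generated group.
\item[(d)] $\Gamma=\FF_{m}/\gamma_{c}(R)$, where $R\neq\{e\}$ is a normal subgroup of infinite index in the free group $\FF_{m}$, and $\gamma_{c}(R)$, $c\geq 2$, is a term of its lower central series. This includes the nonabelian free solvable groups.
\end{enumerate}
\end{theorem}

In the setting in which $l^{p}$-Betti numbers are defined, this settles the conjecture for all elementary amenable groups.

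\begin{cor}\label{C:elementary}
If $\Gamma$ is an infinite elementary amenable group of type $FP_{\infty}$, then $H^{k}_{l^{p}}(\Gamma)=0$ for all $k$ and all $1<p<\infty$. In particular, if an infinite elementary amenable group $\Gamma$ acts properly and cocompactly on a contractible simplicial complex $X$, then the reduced $l^{p}$-homology and cohomology of $X$ vanish, and $\beta^{(p)}_{\Sigma,k}(X,\Gamma)=0$ for all $k$, $\Sigma$ and $1<p<\infty$.
\end{cor}

We do not settle the conjecture for arbitrary amenable groups. Section \ref{S:closing} describes the first cases that our methods miss.

Neither F\o lner sets nor dimension appear in the proofs. We use two different arguments, according to whether the unipotent part of the group has finite or infinite rank.

In finite rank, each place of a number field gives a family of quasi-isometries of $\Gamma$ which behave like central translations on a half-space. The product formula says that these half-spaces cover $\Gamma$, and this turns out to be as good as having an infinite center. The argument for central elements is Gromov's (compare \cite[Proposition 15]{Pan}). Our use of the cover is modeled on the Lusternik--Schnirelmann bound for cup length.

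In infinite rank, we truncate a cycle along a set at whose boundary many new independent elements of the unipotent subgroup appear. We repair the truncation by coning its boundary off to infinity in a random new direction. The cone grows polynomially, with an exponent that depends on the nilpotency class but not on the rank. Averaging over the directions gains a power that grows with the rank. In degree one this is the method of random paths for constructing flows of finite energy \cite[Chapter 2]{LP}. The truncations come from valuations, in the spirit of Bieri and Strebel \cite{BS}.

\section{Cycles and Permanence Properties}

We work throughout with the dual form of the problem. A \emph{$k$-chain} is a function on $\Gamma^{k+1}$, thought of as a formal sum of tuples. It is \emph{$F$-small} if every tuple in its support is $F$-small. Its \emph{vertices} are the entries of the tuples in its support. Let $C_{k}^{q}(\Gamma)$ be the space of $q$-summable $k$-chains which are $F$-small for some scale $F$. This is the dual of $C^{k}_{p}(\Gamma)$ under
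\[\ip{z,\omega}=\sum_{\sigma}z(\sigma)\omega(\sigma).\]
The usual boundary operator $\del$ is bounded on the $F$-small chains for each $F$, and $\ip{\del b,\omega}=\ip{b,\delta\omega}$. An \emph{$l^{q}$-cycle} is an element of $C_{k}^{q}(\Gamma)\cap\ker\del$, and an \emph{$l^{p}$-cocycle} is an element of $C^{k}_{p}(\Gamma)\cap\ker\delta$. Every element of $C^{q}_{0}(\Gamma)$ counts as a cycle.

\begin{definition}
We call $\Gamma$ \emph{$p$-acyclic} if $\ip{z,\omega}=0$ for every $l^{q}$-cycle $z$ and every $l^{p}$-cocycle $\omega$ of the same degree $k\geq 1$.
\end{definition}

By the Hahn--Banach theorem, this says that $H^{k}_{l^{p}}(\Gamma)=0$ for all $k\geq 1$. Since $H^{0}_{l^{p}}(\Gamma)=0$ for every infinite group, our task is to prove $p$-acyclicity.

A map $f$ between sets induces a chain map $f_{*}$ by acting on each entry of a tuple. For two maps $f,f'$ the \emph{prism operator}
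\[P_{f,f'}(x_{0},\dots,x_{k})=\sum_{i=0}^{k}(-1)^{i}(fx_{0},\dots,fx_{i},f'x_{i},\dots,f'x_{k})\]
satisfies
\begin{equation}\label{E:prism}
\del P_{f,f'}+P_{f,f'}\del=f'_{*}-f_{*}.
\end{equation}
Say that $f\colon\Gamma\to\Gamma$ has \emph{bounded displacement} on $Y\subseteq\Gamma$ if $\{g^{-1}f(g):g\in Y\}$ is finite. If this holds for $Y=\Gamma$, then $f_{*}$ and $P_{\id,f}$ preserve $C^{q}_{*}(\Gamma)$. In that case \eqref{E:prism} gives
\begin{equation}\label{E:close}
\ip{f_{*}z,\omega}=\ip{z,\omega}
\end{equation}
for all $l^{q}$-cycles $z$ and $l^{p}$-cocycles $\omega$.

\begin{lemma}\label{L:perm}
\begin{enumerate}
\item[(i)] Let $H\leq\Gamma$ be $p$-acyclic and let $D\subseteq\Gamma$ be finite. An $l^{q}$-cycle of positive degree with all its vertices in $HD$ pairs trivially with every $l^{p}$-cocycle. In particular, a group with a $p$-acyclic subgroup of finite index is $p$-acyclic, and finite groups are $p$-acyclic.
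\item[(ii)] If every finitely generated subgroup of $\Gamma$ is $p$-acyclic, then so is $\Gamma$.
\item[(iii)] If $N$ is a finite normal subgroup and $\Gamma/N$ is $p$-acyclic, then so is $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) There is a map of bounded displacement on $\Gamma$ sending $HD$ into $H$. Apply \eqref{E:close} and restrict the cocycle to $H$. For the last assertion, note that the trivial group is $p$-acyclic.

(ii) Let $z$ be an $F$-small cycle and let $H$ be generated by $F$. Each $F$-small tuple lies in a single coset $gH$. So $z$ is the norm convergent sum of its restrictions to these cosets. Each restriction is a left translate of a cycle of $H$, and thus pairs trivially with every cocycle.

(iii) Let $\pi\colon\Gamma\to\Gamma/N$ be the quotient map and let $s$ be a set-theoretic section. Then $s\pi$ has bounded displacement, so $\ip{z,\omega}=\ip{\pi_{*}z,s^{*}\omega}$. As $N$ is finite, $\pi_{*}z$ is an $l^{q}$-cycle and $s^{*}\omega$ is an $l^{p}$-cocycle of $\Gamma/N$.
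\end{proof}

\section{Vanishing In The Case of Global Fields}\label{S:global}

The aim of this section is to treat groups with an abelian normal subgroup on which conjugation is by scalars from a global field. We first isolate the properties of central translations that are needed, and show that it is enough to have them on each member of a finite cover. We then construct the cover from the places of the field.

\begin{definition}
Let $M$ be a normal subgroup of $\Gamma$, let $\pi\colon\Gamma\to\Gamma/M$ be the quotient map, and let $U\subseteq\Gamma/M$. An \emph{escaping sequence over $U$} is a sequence of bijections $f_{n}\colon\Gamma\to\Gamma$ such that
\begin{enumerate}
\item $\pi\circ f_{n}=\pi$ for all $n$,
\item for every $s\in\Gamma$ the set $\{f_{n}(g)^{-1}f_{n}(gs):g\in\Gamma,\ n\geq 1\}$ is finite,
\item for every $g\in\Gamma$ the sequence $f_{n}(g)$ eventually leaves each finite set,
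\item each $f_{n}$ has bounded displacement on $\pi^{-1}(U)$.
\end{enumerate}
No uniformity in $n$ is required in (4).
\end{definition}

\begin{proposition}\label{P:cover}
If $\Gamma/M=U_{1}\cup\dots\cup U_{r}$ and there is an escaping sequence over each $U_{i}$, then $\Gamma$ is $p$-acyclic.
\end{proposition}

\begin{proof}
Suppose that $\ip{z,\omega}\neq 0$ for an $F$-small $l^{q}$-cycle $z$ and an $l^{p}$-cocycle $\omega$. We construct $l^{q}$-cycles $z_{0}=z,z_{1},\dots,z_{r}$ such that $\ip{z_{i},\omega}\neq0$, and such that each tuple in $\supp z_{i}$ projects to a $\pi(F)$-small tuple whose first entry lies outside $U_{1}\cup\dots\cup U_{i}$. The second condition forces $z_{r}=0$, which is a contradiction.

Given $z_{i-1}$, let $(f_{n})$ be an escaping sequence over $U_{i}$. Define
\[f_{n}'(g)=\begin{cases}f_{n}(g),&\text{if $\pi(g)\in U_{i}\pi(F)$,}\\ g,&\text{otherwise.}\end{cases}\]
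By (2) and (4), $f_{n}'$ has bounded displacement on $\Gamma$. Hence $\ip{(f'_{n})_{*}z_{i-1},\omega}=\ip{z_{i-1},\omega}$ by \eqref{E:close}.

On the other hand, (2) and the injectivity of $f_{n}$ show that the functions $\sigma\mapsto\omega(f_{n}\sigma)$ are bounded in $l^{p}(\supp z_{i-1})$. By (2) and (3) they tend to zero pointwise. Thus $\ip{(f_{n})_{*}z_{i-1},\omega}\to0$. For large $n$ the $l^{q}$-cycle
\[z_{i}=(f'_{n})_{*}z_{i-1}-(f_{n})_{*}z_{i-1}\]
therefore pairs nontrivially with $\omega$.

Both $f_{n}$ and $f_{n}'$ preserve the projection of a tuple. They agree on every tuple whose projection is $\pi(F)$-small and begins in $U_{i}$. So $z_{i}$ has the required support.
\end{proof}

\begin{cor}\label{C:nilpotent}
If infinitely many elements of $\Gamma$ have finite conjugacy class, then $\Gamma$ is $p$-acyclic. In particular, nilpotent groups are $p$-acyclic.
\end{cor}

\begin{proof}
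Take $M=\Gamma$. Left translations by distinct elements with finite conjugacy class form an escaping sequence. An infinite finitely generated nilpotent group has infinite center, so the second statement follows from Lemma \ref{L:perm}.
\end{proof}

\begin{theorem}\label{T:global}
Let $\Gamma$ be finitely generated and let $K$ be a global field. Suppose that $\Gamma$ has an infinite normal subgroup $M$, identified with an additive subgroup of $K$, and that there is a homomorphism $\chi\colon\Gamma\to K^{\times}$ with
\[gmg^{-1}=\chi(g)m\quad\text{for $g\in\Gamma$, $m\in M$.}\]
Then $\Gamma$ is $p$-acyclic.
\end{theorem}

\begin{proof}
If $\chi(\Gamma)$ is finite, apply Corollary \ref{C:nilpotent}. Otherwise let $R$ be the subring generated by $\chi(\Gamma)$. Its fraction field is a global field. Replacing $M$ by the normal subgroup $Rm\cong R$ for some $m\neq0$, we may assume that $M=R$ and that $K$ is the fraction field of $R$.

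Let $S$ consist of the archimedean places of $K$ together with the places at which some $\chi(g)$ is not a unit. This set is finite and nonempty. The ring $\mathcal O_{S}$ of $S$-integers is the integral closure of $R$, and it is a finite $R$-module because $R$ is a finitely generated ring. So $R$ contains a nonzero ideal of $\mathcal O_{S}$, and thus has finite index in $\mathcal O_{S}$. It follows that $R$, like $\mathcal O_{S}$, is discrete and cocompact in $V=\prod_{v\in S}K_{v}$. Choose a compact set $C\subseteq V$ and a map $w\mapsto[w]$ from $V$ to $R$ with $w-[w]\in C$.

For $a\in V$ define
\[f_{a}(g)=g\,[\chi(g)^{-1}a],\]
where the bracket is regarded as an element of $M\leq\Gamma$. Since $\chi$ is trivial on $M$, the map $f_{a}$ is a right translation on each coset of $M$. So it is a bijection satisfying (1). If $s\in\Gamma$ and $w=\chi(g)^{-1}a$, then
\[f_{a}(g)^{-1}f_{a}(gs)=s\,\bigl([\chi(s)^{-1}w]-\chi(s)^{-1}[w]\bigr).\]
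The element in parentheses lies in the finite set $R\cap(\chi(s)^{-1}C-C)$. This proves (2), uniformly in $a$.

Fix $v\in S$ and let $a_{n}\to\infty$ in $K_{v}\subseteq V$. Then $(f_{a_{n}})$ satisfies (3). It satisfies (4) for
\[U_{v}=\{gM:|\chi(g)|_{v}\geq1\},\]
because $\chi(g)^{-1}a_{n}$ remains bounded as $gM$ ranges over $U_{v}$. The product formula gives $\prod_{v\in S}|\chi(g)|_{v}=1$, so the sets $U_{v}$ cover $\Gamma/M$. Now apply Proposition \ref{P:cover}.
\end{proof}

We shall use the following consequence of the Tits alternative \cite{Tits} and the Lie--Kolchin theorem: a finitely generated amenable subgroup of $GL_{n}(K)$ has a finite index subgroup which is conjugate, over a finite extension of $K$, to a group of upper triangular matrices.

\begin{proof}[Proof of Theorem \ref{T:more}(b)]
By Lemma \ref{L:perm} we may assume that $\Gamma$ is finitely generated and upper triangular over a global field $K$. The unitriangular group has a series of subgroups, normal in the triangular group, whose factors are copies of $K$ on which conjugation is by scalars. Intersect this series with $\Gamma$.

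If all the resulting groups are finite, then $\Gamma$ has a finite normal subgroup with abelian quotient, and we use Corollary \ref{C:nilpotent} and Lemma \ref{L:perm}(iii). Otherwise there are consecutive terms $N'\leq N''$ with $N'$ finite and $N''$ infinite. Theorem \ref{T:global} applies to $\Gamma/N'$ with $M=N''/N'$, and we use Lemma \ref{L:perm}(iii) again.
\end{proof}

\section{Polynomial Fillings In Nilpotent Groups}\label{S:poly}

It is well known that cycles in a nilpotent group have fillings of polynomial size (see \cite[Section 5]{Gro} and \cite{Ril}). We need two further features: the exponent must not depend on the rank, and the filling must stay near the convex hull of the cycle in an abelian quotient. For this reason we give a proof. All chains in this section are finitely supported. A cycle is \emph{reduced} if it has positive degree or if its coefficients sum to zero.

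\begin{lemma}\label{L:poly}
For $c\geq1$ and $k\geq0$ there is a number $a=a(c,k)$ with the following property. Let $\Lambda$ be a finitely generated torsion-free nilpotent group of class at most $c$, with a word metric. Let $\psi$ be a homomorphism from $\Lambda$ to a finite-dimensional real normed space, and let $F$ be a scale in $\Lambda$. Then there are a constant $C$ and a scale $F'$ such that, if $y$ is a reduced $F$-small $k$-cycle whose vertex set $Y$ has diameter at most $T$, where $T\geq1$, then $y=\del b$ for an $F'$-small chain $b$ satisfying
\begin{enumerate}
\item[(i)] $\|b\|_{1}\leq CT^{a}\|y\|_{1}$,
\item[(ii)] every vertex $u$ of $b$ is within $CT^{a}$ of $Y$, and $\psi(u)$ is within $C$ of $\conv\psi(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $C$ for constants which do not depend on $y$ or $T$. We may assume $y\neq0$ and, after a translation, that $e\in Y$.

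By Malcev's theorem \cite[Chapter II]{Rag}, $\Lambda$ is a cocompact lattice in a simply connected nilpotent Lie group $G$ of class at most $c$, and $\psi$ extends to a continuous homomorphism on $G$. Fix a left invariant Riemannian metric $d$ on $G$. On $\Lambda$ it is bi-Lipschitz to the word metric, and we have the standard estimates
\[d(e,\exp X)\leq|X|,\qquad|\log g|\leq C(1+d(e,g))^{c}.\]
In the left trivialization, the differential of $\exp$ at $X$ is $(1-e^{-\ad X})/\ad X$. This operator and its inverse are polynomials of degree less than $c$ in $\ad X$, so both have norm at most $C(1+|X|)^{c-1}$.

Attach to each tuple $\sigma=(g_{0},\dots,g_{m})$ in $G$ a singular simplex $\Delta\sigma$ as follows. For $m=0$ it is the point $g_{0}$. For $m\geq1$, write a point of the standard simplex as $(1-s)e_{0}+sx$ with $x$ in the face opposite to $e_{0}$, and send it to
\[g_{0}\exp\bigl(s\log\bigl(g_{0}^{-1}\,\Delta(g_{1},\dots,g_{m})(x)\bigr)\bigr).\]
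Then $\Delta$ is a chain map commuting with left translations. Each $\Delta\sigma$ is Lipschitz, and $\psi\circ\Delta\sigma$ is affine.

Up to translation there are finitely many $F$-small tuples of length $k+1$. So $\Delta\sigma$ is $C$-Lipschitz for $\sigma\in\supp y$. For such $\sigma$ the estimates above show that $\log\circ\Delta\sigma$ is bounded by $CT^{c}$ and is $CT^{c^{2}}$-Lipschitz. Its linear cone from $0$ satisfies the same bounds, and hence $\Delta(e,\sigma)$ is $CT^{2c^{2}}$-Lipschitz. Put $y'=\sum_{\sigma}y(\sigma)(e,\sigma)$. Since $y$ is a reduced cycle, $\del y'=y$.

Let $\Sd$ be barycentric subdivision of singular chains, and let $D$ be the usual homotopy with $\del D+D\del=\id-\Sd$ (see the proof of \cite[Proposition 2.21]{Hat}). In degrees at most $k+1$ these operators have $l^{1}$-norm at most some $\kappa=\kappa(k)\geq 1$. They replace a simplex by simplices contained in its image. Subdivision multiplies the diameters of affine $(k+1)$-simplices by at most $\frac{k+1}{k+2}$. Thus there is an integer $n\leq C+\beta\log T$, with $\beta$ depending only on $c$ and $k$, such that all simplices in $\Sd^{n}\Delta y'$ have images of diameter at most $1$.

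Choose a map $G\to\Lambda$ which is the identity on $\Lambda$ and moves points a bounded distance. Applying it to the vertices of singular simplices gives a chain map $\operatorname{vert}$ from singular chains of $G$ to chains of $\Lambda$. Set
\[b=\operatorname{vert}\Bigl(\Sd^{n}\Delta y'+\sum_{i=0}^{n-1}D\Sd^{i}\Delta y\Bigr).\]
Then $\del b=\operatorname{vert}(\Delta y)=y$. Every singular simplex in this formula has image of diameter at most $C$, so $b$ is $F'$-small for a scale $F'$ independent of $y$. Also
\[\|b\|_{1}\leq(2\kappa)^{n+1}\|y\|_{1}\leq CT^{\beta\log(2\kappa)}\|y\|_{1}.\]
Finally, each vertex of $b$ is within $C$ of the image of some $\Delta(e,\sigma)$ with $\sigma\in\supp y$. This image lies within $CT^{c}$ of $e$, and $\psi$ maps it into $\conv\psi(Y)$. This proves (ii).
\end{proof}

We now pass from nilpotent groups to extensions of them. The following data are fixed for the rest of this section and for the next.
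\begin{itemize}
\item $N$ is a torsion-free nilpotent normal subgroup of $\Gamma$ of class at most $c$, and $\pi\colon\Gamma\to\Gamma/N$ is the quotient map.
\item $E$ is a real vector space with a linear action of $\Gamma/N$.
\item $\Psi\colon\Gamma\to E$ is a crossed homomorphism, that is, $\Psi(gh)=\Psi(g)+g\Psi(h)$.
\end{itemize}
Thus $\Psi|_{N}$ is a homomorphism, and $\Psi(gug^{-1})=g\Psi(u)$ for $u\in N$. We call a subset of $E$ \emph{bounded} if it is a bounded subset of a finite-dimensional subspace.

Let $F$ be a scale in $\Gamma$, and let $A=\{u_{1},\dots,u_{m}\}\subseteq N$. For $n\in\ZZ^{m}$ put
\[w(n)=u_{1}^{n(1)}\cdots u_{m}^{n(m)}.\]
A \emph{labelled tuple} is a tuple $\sigma=((g_{0},n_{0}),\dots,(g_{k},n_{k}))$ in $\Gamma\times\ZZ^{m}$ such that $(g_{0},\dots,g_{k})$ is $F$-small. Its \emph{size} is $1+\max_{i}\|n_{i}\|_{\infty}$. The labelled tuples span a chain complex on which $\Gamma$ acts freely, by left translation of the $g_{i}$. We think of $\sigma$ as a large simplex with corners $g_{i}w(n_{i})$. The next proposition subdivides all such simplices consistently.

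\begin{proposition}\label{P:rho}
There are numbers $a_{k}$, depending only on $c$ and $k$, for which the following holds. Given $F$ and $A$, there are scales $F_{k}$, constants $C_{k}$, finitely generated subgroups $\Lambda_{k}\leq N$, bounded convex sets $\Omega_{k}\subseteq E$, and a $\Gamma$-equivariant chain map $\rho$ from labelled tuples to chains of $\Gamma$ such that, for $\sigma=((g_{i},n_{i}))_{i=0}^{k}$ of size $T$:
\begin{enumerate}
\item[(i)] if all $n_{i}=0$, then $\rho\sigma=(g_{0},\dots,g_{k})$;
\item[(ii)] $\rho\sigma$ is $F_{k}$-small and $\|\rho\sigma\|_{1}\leq C_{k}T^{a_{k}}$;
\item[(iii)] every vertex of $\rho\sigma$ has the form $g_{i}u$, where $u\in\Lambda_{k}$ has word length at most $C_{k}T^{a_{k}}$ in $\Lambda_{k}$;
\item[(iv)] $\Psi$ maps every vertex of $\rho\sigma$ into $\conv\{\Psi(g_{i}w(n_{i})):0\leq i\leq k\}+g_{0}\Omega_{k}$.
\end{enumerate}
\end{proposition}

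\begin{proof}
In degree zero put $\rho(g,n)=gw(n)$, with $\Lambda_{0}=\ip{A}$, $a_{0}=1$, $F_{0}=F$ and $\Omega_{0}=\{0\}$. Suppose that $\rho$ has been defined in degrees less than $k$. Let $\Lambda_{k}$ be generated by the groups $s\Lambda_{k-1}s^{-1}$ for $s\in F$. On tuples with zero labels we define $\rho$ by (i). By equivariance it remains to treat the other tuples $\sigma$ with $g_{0}=e$. For these, all the $g_{i}$ lie in $F$. Write $Z=\conv\{\Psi(g_{i}w(n_{i}))\}$. Below, constants and bounded sets do not depend on $\sigma$.

The chain $y=\rho(\del\sigma)$ is a reduced $F_{k-1}$-small cycle with $\|y\|_{1}\leq CT^{a_{k-1}}$. For each vertex $x$ of $y$ choose an expression $x=g_{i}u$ as in (iii), and set
\[\phi(x)=xg_{i}^{-1}=g_{i}ug_{i}^{-1}\in\Lambda_{k}.\]
The word length of $\phi(x)$ is at most $CT^{a_{k-1}}$. We have $\Psi(\phi(x))=\Psi(x)-\Psi(g_{i})$. So by (iv) in degree $k-1$, both $\Psi(x)$ and $\Psi(\phi(x))$ lie in $Z+\Omega$ for a bounded convex set $\Omega$.

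The chains $\phi_{*}y$ and $P_{\id,\phi}y$ are $FF_{k-1}F$-small, and $\phi_{*}y$ is a reduced cycle of $\Lambda_{k}$. Let $b$ be the filling of $\phi_{*}y$ given by Lemma \ref{L:poly} for $\psi=\Psi|_{\Lambda_{k}}$, and define
\[\rho\sigma=b-P_{\id,\phi}y.\]
By \eqref{E:prism}, $\del\rho\sigma=y=\rho\del\sigma$. Properties (ii)--(iv) follow from the conclusions of Lemma \ref{L:poly}, with $a_{k}=a_{k-1}(1+a(c,k-1))$.
\end{proof}

\section{Filling Thin Cycles}\label{S:thin}

On an infinite amenable group the boundary operator need not have closed range, so we cannot expect a small $l^{q}$-cycle to have a small filling. In this section we show that it does have one if it is confined to a set of sufficiently large codimension. Keep $N,E,\Psi$ as above. Fix in addition a $\Gamma$-invariant family $\mathcal L$ of linear subspaces of $E$ such that
\begin{equation}\label{E:finitetypes}
\{L\cap E':L\in\mathcal L\}\text{ is finite for each finite-dimensional $E'\subseteq E$.}
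\end{equation}

\begin{definition}
Let $A\subseteq N$ be finite, let $L\in\mathcal L$ and let $j\geq1$. A set $Y\subseteq\Gamma$ is \emph{$(A,L,j)$-thin} if for every $g\in Y$ we have $\Psi(g)\in L$, and the vectors $g\Psi(u)$, $u\in A$, span a subspace of dimension at least $j$ in $E/L$.
\end{definition}

\begin{theorem}\label{T:thin}
For each $k\geq0$ there is an integer $j=j(c,k,p)$ with the following property. For every scale $F$ and finite set $A\subseteq N$ there are a scale $F'$ and a constant $C$ such that, if $r$ is an $F$-small $l^{q}$-cycle of degree $k$ whose vertex set $Y$ is $(A,L,j)$-thin for some $L\in\mathcal L$, then
\[r=\del b,\qquad\|b\|_{q}\leq C\|r\|_{q},\]
for an $F'$-small chain $b$ with all its vertices in $YN$.
\end{theorem}

The order of the quantifiers matters: $j$ does not depend on $A$, and neither $F'$ nor $C$ depends on $L$.

\begin{proof}
Let $a=\max(a_{k},a_{k+1})$, in the notation of Proposition \ref{P:rho}, and choose
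\begin{equation}\label{E:j}
j\geq k+p(a+2).
\end{equation}
Given $F$ and $A=\{u_{1},\dots,u_{m}\}$, let $\rho$ be as in that proposition. Let $J\colon\RR^{m}\to E$ be the linear map sending the standard basis to $\Psi(u_{1}),\dots,\Psi(u_{m})$. Then
\[\Psi(gw(n))=\Psi(g)+gJn.\]
Constants $C$ below do not depend on $r$, $L$ or the parameter $t$.

\emph{Step 1. The random cone.} Let $(\xi_{g})_{g\in\Gamma}$ be independent and uniformly distributed on $[0,1]^{m}$. For integers $t\geq0$ define
\[\iota_{t}\colon\Gamma\to\Gamma\times\ZZ^{m},\qquad\iota_{t}(g)=(g,\lfloor t\xi_{g}\rfloor),\]
with the integer part taken in each coordinate. For an $F$-small tuple $\sigma$ set
\[S_{t}\sigma=\mathbb E\bigl[\rho\,(\iota_{t})_{*}\sigma\bigr],\qquad H_{t}\sigma=\mathbb E\bigl[\rho\,P_{\iota_{t},\iota_{t+1}}\sigma\bigr].\]
Each expectation is a finite convex combination of finitely supported chains. The law of $\xi$ is translation invariant, so $S_{t}$ and $H_{t}$ are equivariant. There are finitely many orbits of $F$-small tuples in each degree, so both extend to bounded operators on the $F$-small $l^{q}$-chains. By Proposition \ref{P:rho}(i) and \eqref{E:prism},
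\[S_{0}r=r,\qquad\del H_{t}r=S_{t+1}r-S_{t}r.\]
We will prove that
\begin{equation}\label{E:decay}
\|S_{t}r\|_{q}+\|H_{t}r\|_{q}\leq Ct^{-2}\|r\|_{q}\quad\text{for $t\geq1$.}
\end{equation}
Granting this, $b=-\sum_{t\geq0}H_{t}r$ satisfies $\del b=r$ and $\|b\|_{q}\leq C\|r\|_{q}$. By Proposition \ref{P:rho}(ii) and (iii), it is $F_{k+1}$-small and its vertices lie in $YN$.

To prove \eqref{E:decay}, fix $t\geq1$. Let $O$ be either $S_{t}$ or $H_{t}$, and let $O_{\xi}$ be the random operator of which it is the expectation. For every $F$-small $\sigma$ of degree $k$ and every $\xi$,
\begin{equation}\label{E:column}
\|O_{\xi}\sigma\|_{1}\leq Ct^{a}.
\end{equation}

\emph{Step 2. The cone rarely meets a given affine subspace.} Let $\sigma=(s_{0},\dots,s_{k})$ be $F$-small with $s_{0}=e$. Let $L'\in\mathcal L$ be such that each map $s_{i}J$ has rank at least $j$ modulo $L'$. We claim that for every $v\in E$,
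\begin{equation}\label{E:rare}
\mathbb P\bigl(O_{\xi}\sigma\text{ has a vertex $x$ with }\Psi(x)\in v+L'\bigr)\leq Ct^{k-j}.
\end{equation}

The labelled tuples that occur in the definition of $O_{\xi}\sigma$ have entries $(s_{i},n)$ with $\|n-t\xi_{s_{i}}\|_{\infty}\leq2$. So by Proposition \ref{P:rho}(iv), for each vertex $x$ the vector $\Psi(x)$ differs by an element of a fixed bounded set from a convex combination $\sum_{i}\theta_{i}\,t\,s_{i}J\xi_{s_{i}}$. Round the numbers $t\theta_{i}$ to nonnegative integers $m_{i}$ with sum $t$. We obtain
\begin{equation}\label{E:location}
\Psi(x)\in\sum_{i=0}^{k}m_{i}\,s_{i}J\xi_{s_{i}}+\Omega,
\end{equation}
where the bounded set $\Omega$ does not depend on $t$, $\sigma$ or $\xi$. There are at most $(t+1)^{k}$ possibilities for $(m_{0},\dots,m_{k})$.

Let $E'$ be a finite-dimensional subspace containing $\Omega$ and all $sJ(\RR^{m})$ with $s\in F$. Let $\Pi\colon E'\to E'/(E'\cap L')$ be the quotient map. If $v+L'$ misses $E'$, the event in \eqref{E:rare} is empty, so we may assume $v\in E'$. By \eqref{E:location}, the event implies that for some choice of the $m_{i}$,
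\[\sum_{i=0}^{k}m_{i}\,\Pi s_{i}J\xi_{s_{i}}\in\Pi v-\Pi\Omega.\]
Fix the $m_{i}$, and choose an entry $s$ of $\sigma$ for which $\mu=\sum_{s_{i}=s}m_{i}$ is at least $t/(k+1)$. Condition on all $\xi_{g}$ with $g\neq s$. The last display then confines $\Pi sJ\xi_{s}$ to a fixed translate of $-\mu^{-1}\Pi\Omega$. The linear map $\Pi sJ$ has rank at least $j$, so this has probability at most $Ct^{-j}$. The constant is uniform because, by \eqref{E:finitetypes}, only finitely many pairs $(\Pi,s)$ can occur. Summing over the choices of the $m_{i}$ proves \eqref{E:rare}.

\emph{Step 3. The Schur test.} Write $O(\sigma,\tau)$ for the coefficient of $\tau$ in $O\sigma$. By \eqref{E:column},
\[\sup_{\sigma}\sum_{\tau}|O(\sigma,\tau)|\leq Ct^{a}.\]
We claim that also
\begin{equation}\label{E:row}
\sup_{\tau}\sum_{\sigma\in\supp r}|O(\sigma,\tau)|\leq Ct^{a+k-j}.
\end{equation}

Fix $\tau$, with first entry $h$. Write each $\sigma\in\supp r$ as $g\sigma'$, where $\sigma'=(s_{0},\dots,s_{k})$ and $s_{0}=e$. If $O(\sigma,\tau)\neq0$, then $\pi(g)\in\pi(hF)$ by Proposition \ref{P:rho}(iii). So at most $|F|^{k+1}$ pairs $(\sigma',\pi(g))$ contribute, and we may fix one of them. The subspace $L'=g^{-1}L$ and the vector $v=g^{-1}\Psi(h)$ depend only on $\pi(g)$. Since $gs_{i}\in Y$, each $s_{i}J$ has rank at least $j$ modulo $L'$.

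By equivariance, $O(g\sigma',\tau)=O(\sigma',g^{-1}\tau)$. The tuples $g^{-1}\tau$ are distinct for distinct $g$. Because $\Psi(g)\in L$, their first entries satisfy
\[\Psi(g^{-1}h)=g^{-1}\bigl(\Psi(h)-\Psi(g)\bigr)\in v+L'.\]
So the contribution of our pair is at most the expected $l^{1}$-norm of the part of $O_{\xi}\sigma'$ carried by tuples whose first entry lies in $\Psi^{-1}(v+L')$. By \eqref{E:column} and \eqref{E:rare}, this is at most $Ct^{a}t^{k-j}$. This proves \eqref{E:row}.

The Schur test now gives
\[\|Or\|_{q}\leq(Ct^{a})^{1/q}(Ct^{a+k-j})^{1/p}\|r\|_{q}=Ct^{a+(k-j)/p}\|r\|_{q},\]
and \eqref{E:decay} follows from \eqref{E:j}.
\end{proof}

We shall use the theorem in the following form. For $X\subseteq\Gamma$ put
\[\del_{F}X=\{g\in X:gF\not\subseteq X\}.\]

\begin{cor}\label{C:cut}
Let $k\geq1$ and $j=j(c,k-1,p)$. Let $z$ be an $F$-small $l^{q}$-cycle of degree $k$ with vertex set $Y$, and let $\omega$ be an $l^{p}$-cocycle with $\ip{z,\omega}\neq0$. Suppose that there are a finite set $A\subseteq N$, subspaces $L_{n}\in\mathcal L$ and sets $X_{n}\subseteq\Gamma$ such that
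\begin{enumerate}
\item[(i)] every $g\in\Gamma$ lies in $X_{n}$ for all large $n$,
\item[(ii)] $\del_{F}X_{n}$ is $(A,L_{n},j)$-thin for all $n$.
\end{enumerate}
Then for some $n$ there is an $l^{q}$-cycle $z'$ with $\ip{z',\omega}\neq0$ whose vertices lie in $(Y\cap X_{n})N$.
\end{cor}

\begin{proof}
Let $z_{n}$ be the restriction of $z$ to the tuples with all entries in $X_{n}$. By (i), $\|z-z_{n}\|_{q}\to0$. So the cycles
\[r_{n}=\del z_{n}=-\del(z-z_{n})\]
tend to zero in norm. The first expression for $r_{n}$ shows that its vertices lie in $Y\cap X_{n}$. The second shows that each tuple in its support is a face of an $F$-small tuple with an entry outside $X_{n}$. Hence its vertices lie in $\del_{F}X_{n}$.

Theorem \ref{T:thin} gives chains $b_{n}$, all $F'$-small for a single scale $F'$, with vertices in $(Y\cap X_{n})N$, such that $\del b_{n}=r_{n}$ and $\|b_{n}\|_{q}\to0$. Then $z_{n}-b_{n}$ is a cycle, and $\ip{z_{n}-b_{n},\omega}\to\ip{z,\omega}$.
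\end{proof}

\section{$l^{p}$-Cohomology of Linear Groups}\label{S:linear}

We now combine the results of Sections \ref{S:global} and \ref{S:thin}. When the nilpotent normal subgroup has infinite rank, we cut a cycle once for each relevant place of a function field. The cycle is then trapped near a subgroup with a smaller abelian quotient, and we can argue by induction.

\begin{theorem}\label{T:nilab}
Suppose that $\Gamma$ has a torsion-free nilpotent normal subgroup $N$ with $\Gamma/N\cong\ZZ^{d}$. Then $\Gamma$ is $p$-acyclic.
\end{theorem}

\begin{proof}
We induct on $d$. If $d=0$ or $N=\{e\}$, we apply Corollary \ref{C:nilpotent}. Every subgroup of $\Gamma$ satisfies the hypothesis with some $d'\leq d$, so by Lemma \ref{L:perm}(ii) we may assume that $\Gamma$ is finitely generated. Since $\ZZ^{d}$ is finitely presented,
\[W=(N/[N,N])\otimes\QQ\]
is then a finitely generated module over $R=\QQ[\ZZ^{d}]$.

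\emph{Case 1: $W$ is finite-dimensional over $\QQ$.} Each factor of the lower central series of $N$ is a quotient of a tensor power of $N/[N,N]$, and so has finite torsion-free rank. Hence the center $Z(N)$ is a nonzero torsion-free abelian group of finite rank. A simple $R$-submodule of $Z(N)\otimes\QQ$ is isomorphic to a number field on which $\ZZ^{d}$ acts by scalars. Its intersection with $Z(N)$ is an infinite normal subgroup of $\Gamma$, and Theorem \ref{T:global} applies.

\emph{Case 2: $W$ is infinite-dimensional.} The support of $W$ then has positive dimension, so it contains a prime $\mathfrak p$ with $\dim R/\mathfrak p=1$. The fraction field $K$ of $R/\mathfrak p$ is a function field in one variable over $\QQ$. It is generated by the image of the natural homomorphism $\chi\colon\Gamma\to\ZZ^{d}\to K^{\times}$. By Nakayama's lemma, $W\otimes_{R}K\neq0$. So there is a nonzero homomorphism $\psi\colon N\to K$ with
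\[\psi(gug^{-1})=\chi(g)\psi(u).\]
Choose $h\in\Gamma$ with $\chi(h)$ transcendental, and define
\[\Psi(g)=(1-\chi(h))^{-1}\psi([g,h]),\qquad\text{where }[g,h]=ghg^{-1}h^{-1}\in N.\]
The identity $[gg',h]=g[g',h]g^{-1}[g,h]$ shows that $\Psi(gg')=\Psi(g)+\chi(g)\Psi(g')$. Also $\Psi|_{N}=\psi$. We regard $\Psi$ as taking values in $E=K\otimes_{\QQ}\RR$.

Let $\nu$ be a normalized discrete valuation of $K$ which is trivial on $\QQ$. Write $\deg_{\nu}=-\nu$ and $\lambda_{\nu}=\deg_{\nu}\circ\chi$. Each $\lambda_{\nu}$ is a homomorphism $\Gamma\to\ZZ$ vanishing on $N$. Let $S$ be the set of $\nu$ with $\lambda_{\nu}\neq0$. It is finite because $\Gamma$ is finitely generated, and it is nonempty because $\chi(h)$ has a pole. Since principal divisors have degree zero, there are positive integers $d_{\nu}$ with
\begin{equation}\label{E:sum}
\sum_{\nu\in S}d_{\nu}\lambda_{\nu}=0.
\end{equation}

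\emph{Claim. Let $\nu\in S$. Let $z$ be an $l^{q}$-cycle of degree $k\geq1$ with vertex set $Y$, and let $\omega$ be an $l^{p}$-cocycle with $\ip{z,\omega}\neq0$. Then there is an $l^{q}$-cycle $z'$ with $\ip{z',\omega}\neq0$, whose vertices lie in $YN$, and on whose vertices $\lambda_{\nu}$ is bounded above.}

We verify the hypotheses of Corollary \ref{C:cut}. For $n\in\ZZ$ put
\[E_{n}=\{x\in K:\deg_{\nu}x\leq n\}\otimes_{\QQ}\RR.\]
Then $gE_{n}=E_{n+\lambda_{\nu}(g)}$. So $\mathcal L=\{E_{n}:n\in\ZZ\}$ is invariant, and it satisfies \eqref{E:finitetypes} because it is totally ordered. Let $z$ be $F$-small, and choose an integer $D\geq1$ with $\lambda_{\nu}(s)\leq D$ and $\deg_{\nu}\Psi(s)\leq D$ for all $s\in F$. Set
\[L_{n}=E_{n+D},\qquad X_{n}=\{g\in\Gamma:\lambda_{\nu}(g)\leq n,\ \Psi(g)\in L_{n}\}.\]
Every $g$ lies in $X_{n}$ for all large $n$. If $g\in X_{n}$ and $s\in F$, then $\Psi(gs)=\Psi(g)+\chi(g)\Psi(s)\in L_{n}$. So $gs$ can leave $X_{n}$ only if $\lambda_{\nu}(gs)>n$. Therefore
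\[\lambda_{\nu}(g)>n-D\quad\text{for $g\in\del_{F}X_{n}$.}\]

Let $c$ be the class of $N$ and let $j=j(c,k-1,p)$. Since $\psi\neq0$ and $\lambda_{\nu}\neq0$, we can find conjugates $u_{1},\dots,u_{j}$ of a single element of $N$ such that
\[2D<\deg_{\nu}\Psi(u_{1})<\dots<\deg_{\nu}\Psi(u_{j}).\]
For $g\in\del_{F}X_{n}$, the elements $\chi(g)\Psi(u_{i})$ have distinct degrees, all greater than $n+D$. So they are linearly independent modulo $L_{n}$. Thus $\del_{F}X_{n}$ is $(\{u_{1},\dots,u_{j}\},L_{n},j)$-thin, and the Claim follows from Corollary \ref{C:cut}.

Now suppose that $\ip{z,\omega}\neq0$ for some $l^{q}$-cycle and $l^{p}$-cocycle of positive degree. Apply the Claim to each $\nu\in S$ in turn. The bounds already obtained persist, since the $\lambda_{\nu}$ vanish on $N$. We arrive at a cycle $z'$ with $\ip{z',\omega}\neq0$ on whose vertices every $\lambda_{\nu}$ is bounded above. By \eqref{E:sum}, each is also bounded below there.

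Fix $\nu\in S$ and let $H=\ker\lambda_{\nu}$. The vertices of $z'$ lie in finitely many cosets of $H$. Since $H/N\cong\ZZ^{d-1}$, the group $H$ is $p$-acyclic by induction. This contradicts Lemma \ref{L:perm}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:more}(a)]
Every finitely generated subgroup of $\Gamma$ has a finite index subgroup as in Theorem \ref{T:nilab}. Apply Lemma \ref{L:perm}(i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
As in Section \ref{S:global}, we may assume that $\Gamma$ is finitely generated and upper triangular. Its commutator subgroup is then unitriangular. So it is nilpotent, and it is torsion-free because the characteristic is zero. Now apply Theorem \ref{T:more}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:elementary}]
An elementary amenable group of type $FP_{\infty}$ has a torsion-free nilpotent-by-abelian subgroup of finite index \cite{Kro,KMN}. So Theorem \ref{T:more}(a) applies. A group acting properly and cocompactly on a contractible simplicial complex $X$ is of type $FP_{\infty}$. Finally, the reduced $l^{p}$-homology of $X$ is dual to its reduced $l^{q}$-cohomology.
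\end{proof}

\section{Wreath Products and Free Solvable Groups}

When $E$ is the regular module, the sets along which we cut can be taken over finite subsets of the quotient. No assumption on the quotient is then needed beyond its being infinite.

\begin{theorem}\label{T:regular}
Let $\Gamma$ be finitely generated, and let $N$ be a torsion-free nilpotent normal subgroup with $Q=\Gamma/N$ infinite. If some crossed homomorphism $\Psi\colon\Gamma\to\RR[Q]$ is nonzero on $N$, then $\Gamma$ is $p$-acyclic.
\end{theorem}

\begin{proof}
Let $\mathcal L$ be the family of subspaces $\RR[B]$ with $B\subseteq Q$. It is invariant. It satisfies \eqref{E:finitetypes} because a finite-dimensional subspace of $\RR[Q]$ is supported on a finite set.

Suppose that $\ip{z,\omega}\neq0$, with $z$ an $F$-small $l^{q}$-cycle of degree $k\geq1$ and $\omega$ an $l^{p}$-cocycle. Let $c$ be the class of $N$ and let $j=j(c,k-1,p)$. As $Q$ is infinite, we can find conjugates $u_{1},\dots,u_{j}$ of an element of $N$ such that the $\Psi(u_{i})$ are nonzero and have disjoint supports. Write $B_{n}$ for the ball of radius $n$ about $e$ in a left invariant word metric on $Q$. Choose $D$ such that $B_{D}$ contains $\pi(F)$, the supports of the $\Psi(s)$ for $s\in F$, and the supports of the $\Psi(u_{i})$. Put
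\[Q_{n}=\{x\in Q:xB_{2D}\subseteq B_{n}\},\qquad L_{n}=\RR[Q_{n}B_{D}],\]
\[X_{n}=\{g\in\Gamma:\pi(g)\in Q_{n},\ \Psi(g)\in L_{n}\}.\]
Every $g$ lies in $X_{n}$ for all large $n$. Let $A$ consist of the elements $hu_{i}h^{-1}$, where $h$ runs over a finite set that projects onto $B_{3D}$.

Let $g\in\del_{F}X_{n}$. For every $s\in F$ we have $\Psi(gs)\in L_{n}$, so $\pi(gs)\notin Q_{n}$ for some $s\in F$. Hence $x=\pi(gh)$ lies outside $B_{n}$ for one of our elements $h$. Then $x$ is at distance greater than $2D$ from $Q_{n}$, so $xB_{D}$ misses $Q_{n}B_{D}$. Thus the vectors
\[g\Psi(hu_{i}h^{-1})=x\Psi(u_{i}),\qquad1\leq i\leq j,\]
are linearly independent modulo $L_{n}$. This shows that $\del_{F}X_{n}$ is $(A,L_{n},j)$-thin.

By Corollary \ref{C:cut}, there is a cycle that pairs nontrivially with $\omega$ and whose vertices project into the finite set $Q_{n}$. Since $N$ is $p$-acyclic by Corollary \ref{C:nilpotent}, this contradicts Lemma \ref{L:perm}(i).
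\end{proof}

\begin{proof}[Proof of Theorem \ref{T:more}(c) and (d)]
In (c) take $N=\bigoplus_{Q}A$. A surjection $A\to\ZZ$ induces a surjection $A\wr Q\to\ZZ[Q]\rtimes Q$, and we let $\Psi$ be its first coordinate.

In (d) take $N=R/\gamma_{c}(R)$ and $Q=\FF_{m}/R$. The group $N$ is free nilpotent, and hence torsion-free. The Fox derivatives, reduced modulo $R$, give a crossed homomorphism $\FF_{m}/[R,R]\to\ZZ[Q]^{m}$. It is injective on $R/[R,R]$ by Magnus' theorem \cite{Mag}. So one of its coordinates, pulled back to $\Gamma$, is nonzero on $N$.

In both cases Theorem \ref{T:regular} applies.
\end{proof}

\section{Closing Remarks}\label{S:closing}

We end with the two places where the argument stops. First, the cone in Theorem \ref{T:thin} runs to infinity inside a fixed finitely generated subgroup of $N$. This is what keeps the filling at a single scale, where the cocycle is under control. If $N$ is locally finite there is no room for such a cone, and this is why Theorem \ref{T:more}(b) is limited to global fields. The first linear example left out is the following.

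\begin{question}
Is $H^{2}_{l^{p}}\bigl((\ZZ/2\ZZ)\wr\ZZ^{2}\bigr)=0$ for all $1<p<\infty$?
\end{question}

By Theorem \ref{T:more}, the answer is yes, in every degree, for both $\ZZ\wr\ZZ^{2}$ and $(\ZZ/2\ZZ)\wr\ZZ$.

Second, the proof of Theorem \ref{T:thin} uses nilpotence only through Lemma \ref{L:poly}, which provides a filling exponent independent of the rank. A substitute for this lemma in solvable groups would be the natural first step towards the next problem.

\begin{question}
Does the reduced $l^{p}$-cohomology of every infinite torsion-free solvable group vanish in all degrees?
\end{question}

\end{document}
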